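\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\T}{\mathcal{T}_g}
\newcommand{\M}{\mathcal{M}_g}
\newcommand{\MF}{\mathcal{MF}_g}
\newcommand{\PMF}{\mathcal{PMF}_g}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\MRG}{\mathcal{MRG}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\JS}{JS}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Sch}{Sch}
\DeclareMathOperator{\Hyp}{Hyp}

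\begin{document}

\title[Fuchsian holonomies of projective structures]{The distribution of Fuchsian holonomies of projective structures on a Riemann surface}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A closed Riemann surface $X$ of genus at least two carries one complex projective structure with Fuchsian holonomy for each integral multi-curve. The Schwarzian derivative of this structure is approximated by a Jenkins--Strebel differential, and its holonomy group uniformizes a new hyperbolic surface. We prove that, for every $X$, these hyperbolic surfaces are dense in moduli space. For all $X$ outside a set of positive Hausdorff codimension, we prove that they equidistribute to the Mirzakhani measure and are asymptotically independent of the critical graphs of the Jenkins--Strebel differentials.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

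\subsection*{Overview.}
Let $X$ be a closed Riemann surface of genus $g\ge2$. A complex projective structure on $X$ amounts to a differential equation $u''+\frac12\phi u=0$, and it is a classical problem to understand the equations whose monodromy is a Fuchsian group. Uniformization provides one. By theorems of Goldman \cite{Gol87} and Tanigawa \cite{Tan97}, there is exactly one for each integral simple closed multi-curve $\alpha$. These structures are called the \emph{Fuchsian centers} of $X$. The holonomy group of the center labeled by $\alpha$ uniformizes a hyperbolic surface $Y(X,\alpha)$. It is the unique hyperbolic surface that becomes conformally equivalent to $X$ when flat cylinders of height $2\pi$ are inserted along $\alpha$, counted with multiplicity. In this paper we ask which hyperbolic surfaces arise in this way from a fixed $X$, and how often.

Dumas \cite{Dum07} showed that the Fuchsian center labeled by $\alpha$ is close to a constant multiple of the Jenkins--Strebel differential $\JS(X,\alpha)$. That differential presents $X$ as a union of flat cylinders glued to a critical graph, just as the Fuchsian center presents $X$ as a union of flat cylinders glued to a hyperbolic surface. Arana-Herrera and Calderon \cite{AC23} proved that the critical graphs, rescaled to a fixed total length, equidistribute to the Kontsevich measure. The surface $Y(X,\alpha)$ is a much finer invariant, since no rescaling takes place. If $\alpha$ has extremal length $L^2$, then its length on $Y(X,\alpha)$ is of order $L^2$, while twisting by a bounded amount along $\alpha$ already moves $Y(X,\alpha)$ a definite distance.

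We show that the surfaces $Y(X,\alpha)$ are dense in moduli space for every $X$, and we find their limiting distribution for all $X$ outside a small set.

\subsection*{Main results.}
Fix a closed, connected, oriented surface $S_g$ of genus $g\ge2$, with Teichm\"uller space $\T$, mapping class group $\Mod_g$, and moduli space $\M$. Let $\MF$ be the space of measured foliations, which we identify with the space of measured laminations, and let $\MF(\ZZ)$ be the set of integral multi-curves. For $X\in\T$ and $L>0$ put
\[
\mathcal S(X,L):=\{\alpha\in\MF(\ZZ) \mid \Ext_X(\alpha)\le L^2\}.
\]
The cardinality of this set is asymptotic to a positive multiple of $L^{6g-6}$. We use the notation $Y(X,\alpha)$ both for the point of $\T$ and for its image in $\M$.

\begin{theorem}\label{theo:dense}
For every $X\in\T$, the hyperbolic surfaces uniformized by the Fuchsian holonomy groups of projective structures on $X$ are dense in $\M$. More precisely, for every non-empty open set $O\subseteq\M$, every $\eps>0$, and all sufficiently large $L$,
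\[
\#\{\alpha\in\mathcal S(X,L)\mid Y(X,\alpha)\in O\}\ge L^{3g-3-\eps}.
\]
\end{theorem}

The \emph{Mirzakhani measure} $\bfm$ is the probability measure on $\M$ whose density at $Y$ with respect to Weil--Petersson volume is proportional to the Thurston measure of $\{\lambda\in\MF\mid \ell_Y(\lambda)\le1\}$; see \cite{Mir08a,Mir08b}.

\begin{theorem}\label{theo:equi}
There is a set $\mathcal E\subseteq\T$ of Hausdorff dimension strictly less than $6g-6$ such that, for every $X\in\T\setminus\mathcal E$,
\[
\lim_{L\to\infty}\frac{1}{\#\mathcal S(X,L)}\sum_{\alpha\in\mathcal S(X,L)}\delta_{Y(X,\alpha)}=\bfm
\]
in the weak-$\star$ topology for measures on $\M$.
\end{theorem}

The general version, Theorem \ref{theo:weights}, allows arbitrary bounded weights on the multi-curves. In particular, one may fix the topological type of $\alpha$. In Theorem \ref{theo:joint} we deduce that, for $X$ outside a set of the same kind, the projective class of $\alpha$, the critical graph of $\JS(X,\alpha)$, and the surface $Y(X,\alpha)$ are asymptotically independent.

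We do not know whether $\mathcal E$ can be taken to be empty. A statement about every $X$ has to exclude arithmetic coincidences. For example, on the square torus the vertical foliation of every Jenkins--Strebel differential is again a multi-curve. Theorem \ref{theo:dense} rests on a non-linearity which is absent in genus one.

\subsection*{Main ideas of proof.}
The equidistribution theorems in \cite{AC22,AC23} are proved by averaging and unfolding. This works because the invariants considered there hardly change when $X$ moves in a small ball. By contrast, moving $X$ a distance $L^{-2}$ typically moves $Y(X,\alpha)$ a definite amount. We therefore proceed differently.

The first step is an exact description of the Fuchsian centers. The \emph{antipodal map} $\Sigma(X,\cdot)$ sends the horizontal foliation of a quadratic differential on $X$ to its vertical foliation. Theorem \ref{theo:quant} says that, in Thurston's shear coordinates, the surfaces $Y(X,\alpha)$ are locally the image of a lattice under a smooth perturbation of the antipodal map. The perturbation is too large to be ignored, but we control all of its derivatives, and both of the remaining arguments tolerate it.

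To prove Theorem \ref{theo:dense} we look for centers whose holonomy has a given pants decomposition of bounded length. A residue computation shows that, on every $X$, the pants decomposition can be chosen so that the corresponding cone of multi-curves has curved antipodal image. That image then contains Diophantine directions. Near them we find long arithmetic progressions of centers along which the lengths of the pants curves vary slowly, while the twists equidistribute by van der Corput's estimate.

To prove Theorem \ref{theo:equi} we exploit the sensitivity to $X$. We show that $X\mapsto Y(X,\alpha)$ oscillates fastest in a single codirection, namely the imaginary part of the cotangent vector $\JS(X,\alpha)$. Non-proportional multi-curves have different codirections. Together with the polynomial mixing of the Teichm\"uller horocycle flow, this gives a power saving bound for the variance of our sums over $X$.

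\subsection*{Related results.}
Theorem \ref{theo:dense} is dual to a theorem of Gupta \cite{Gup14}, who fixed a Fuchsian holonomy and proved that the underlying Riemann surfaces are dense in $\M$. This was extended to other holonomies by Baba and Gupta \cite{BG15} and to punctured surfaces by Saleel \cite{Sal26}. Those proofs approximate a dense grafting ray by integral graftings. When the Riemann surface is fixed instead, rounding a lamination to an integral one changes the hyperbolic surface too much for such an argument.

For fixed $X$, Dumas \cite{Dum06} proved that the limits of the marked surfaces $Y(X,\alpha)$ in Thurston's boundary are given by the antipodal map. We use both this result and \cite{Dum07}; see \cite{Dum09} for a survey. We are not aware of earlier results on the distribution of these surfaces in moduli space. Projective structures with real holonomy were studied by Faltings \cite{Fal83}. Under the name of real opers, they are the spectral parameters in the analytic Langlands correspondence of Etingof, Frenkel, and Kazhdan \cite{EFK23}; see \cite{DW26} for recent progress in higher rank.

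Theorem \ref{theo:quant} is a Bohr--Sommerfeld rule. The principle behind it, that shear coordinates of the holonomy are asymptotic to periods, is well known in the WKB literature \cite{Gai14,IN14}, and \cite{OSWW} contains a counterpart for Higgs bundles. We give a direct proof of the version we need. The cubic form in \S\ref{sec:antipodal} is that of Donagi and Markman \cite{DM96}. The passage from variance bounds to almost everywhere equidistribution is classical \cite{DEL63}. To move between flat and hyperbolic surfaces we use work of Mirzakhani \cite{Mir08a} and of Calderon and Farre \cite{CF24a,CF24b}.

\subsection*{Organization of paper.}
The results we quote are stated in \S\ref{sec:prelim}. In \S\ref{sec:quant} we locate the Fuchsian centers in shear coordinates, and in \S\ref{sec:antipodal} we study the first two derivatives of the antipodal map. Theorem \ref{theo:dense} is proved in \S\ref{sec:dense}. The variance bound is proved in \S\ref{sec:variance}, and Theorem \ref{theo:equi} and its refinements are deduced in \S\ref{sec:equi}.

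\tableofcontents

\section{Preliminaries}\label{sec:prelim}

\subsection*{Outline of this section.}
We fix notation and state what we need about period coordinates, projective structures, shear-bend coordinates, and Teichm\"uller dynamics. Throughout, $n:=3g-3$ and $d:=6g-6$.

\subsection*{Period coordinates.}
Let $Q(X)$ be the space of holomorphic quadratic differentials on $X$. The vertical and horizontal foliations of $q\in Q(X)$ are denoted by $\Re q$ and $\Im q$. By \cite{HM79}, for each $\lambda\in\MF$ there is a unique $\JS(X,\lambda)\in Q(X)$ with horizontal foliation $\lambda$. Its area is $\Ext_X(\lambda)$.

Suppose that $q$ has simple zeros. Let $\widehat X\to X$ be the double cover on which $q$ has a square root $\omega$, let $H$ be the anti-invariant part of $H^1(\widehat X;\RR)$, and let $H_\ZZ$ be the lattice of integral classes in $H$. The space $H$ has dimension $d$ and carries the symplectic form $\langle u,v\rangle:=\frac12\int_{\widehat X}u\wedge v$, which we extend complex bilinearly. We also fix a Euclidean norm $|\cdot|$ on $H$. The period map
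\[
\Per(q):=[\omega]=x+iy\in H\otimes\CC
\]
is a local holomorphic coordinate on the bundle of quadratic differentials over $\T$. We write $q(x,y)$ for its inverse. The area of $q(x,y)$ is $\langle x,y\rangle$.

Given $q_0=q(x_0,y_0)$, the letters $V$ and $W$ will denote small closed balls in $H$ centered at $x_0$ and $y_0$, which we shrink when convenient. Stretching horizontally and vertically defines $q(x,y)$ for all $x\in\RR_{>0}V$ and $y\in\RR_{>0}W$. Its vertical foliation depends only on $x$ and its horizontal foliation depends only on $y$. In this way the two cones become linear charts of $\MF$, and we do not distinguish between a foliation and its coordinate. Differentials near $q_0$ are related by maps which are affine on the triangles of a common triangulation by saddle connections. These maps preserve the horizontal coordinate when $x$ is unchanged, and the vertical coordinate when $y$ is unchanged. See \cite{ABEM12} for background.

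The derivative of $\Per$ along $Q(X)$ is $\phi\mapsto[\phi/2\omega]$. Its image is the space $H^{1,0}$ of anti-invariant holomorphic classes, which projects isomorphically to $H$ under both real and imaginary part. Hence $(X,x)$ and $(X,y)$ are both real analytic local coordinates. The \emph{antipodal map} is defined by
\[
\JS(X,y)=q(\Sigma(X,y),y).
\]
It is real analytic, homogeneous of degree one in $y$, and a local diffeomorphism in each of its two variables.

We call $q$ \emph{generic} if it has simple zeros and no horizontal saddle connection. Equivalently, the lamination $\Im q$ is maximal, that is, its complementary regions are ideal triangles. Maximal laminations have full Thurston measure in $\MF$.

\subsection*{Projective structures.}
Grafting a hyperbolic surface $Y$ along $\lambda\in\MF$ gives a projective structure $\Gr_\lambda Y$ with underlying Riemann surface $\gr_\lambda Y$. By a theorem of Thurston \cite{KT92}, $\Gr$ is a homeomorphism from $\MF\times\T$ to the space of marked projective structures. By Scannell and Wolf \cite{SW02}, $\gr_\lambda$ is a homeomorphism of $\T$; its inverse is denoted by $\pr_\lambda$. By Goldman \cite{Gol87}, the structures whose holonomy is the Fuchsian representation of $Y$ are exactly the $\Gr_{2\pi\alpha}Y$ with $\alpha\in\MF(\ZZ)$. Thus
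\[
Y(X,\alpha)=\pr_{2\pi\alpha}X.
\]

Choose a reference projective structure on each $X\in\T$, depending holomorphically on $X$, for instance by simultaneous uniformization. We identify $q\in Q(X)$ with the projective structure whose Schwarzian derivative relative to the reference structure is $-q/2$. Its holonomy $\hol(q)$ is a point of the $\mathrm{PSL}_2(\CC)$ character variety $\mathcal X_g$, and it depends holomorphically on $(X,q)$ \cite{Dum09}. Let $\Sch(X,\lambda)\in Q(X)$ correspond to $\Gr_\lambda(\pr_\lambda X)$.

\begin{theorem}[{\cite[Theorem 1.1]{Dum07}, \cite[Theorem 1.1]{Dum06}}]\label{theo:dumas}
Let $X\in\T$.
\begin{enumerate}
\item For all $\lambda\in\MF$, $\|\Sch(X,\lambda)-\JS(X,\lambda)\|_{L^1}=O_X\big(1+\sqrt{\Ext_X(\lambda)}\big)$.
\item For $\lambda\ne0$, the surface $\pr_{t\lambda}X$ converges to $[\Re\JS(X,\lambda)]$ in Thurston's compactification as $t\to\infty$.
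\end{enumerate}
\end{theorem}

\subsection*{Horocyclic foliations.}
Let $\mu$ be a maximal geodesic lamination and let $Y\in\T$. The horocyclic arcs in the spikes of $Y\setminus\mu$ extend across $\mu$ to a measured foliation $F_\mu(Y)$, whose transverse measure is length along the leaves of $\mu$.

\begin{theorem}[{\cite[\S9]{Thu86}, \cite{Pap91}}]\label{theo:horo}
The map $F_\mu$ is a homeomorphism from $\T$ onto the open set $\MF(\mu)$ of measured foliations transverse to $\mu$. If $Y_k$ converges in Thurston's compactification to $[F]$, with $F\in\MF(\mu)$, then $F_\mu(Y_k)/s_k\to F$ for some $s_k\to\infty$.
\end{theorem}

When $\mu$ is measured, there is a collapsing map from $Y$ to the flat surface with vertical foliation $F_\mu(Y)$ and horizontal foliation $\mu$ \cite{Mir08a,CF24a}. It is an isometry on each leaf of $\mu$ and sends each ideal triangle onto the three horizontal separatrices of a zero. The point at distance $r$ from the zero along a separatrix is the image of a horocyclic arc of length $e^{-r}$.

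\begin{lemma}\label{lem:cont}
Let $\mu_k\to\mu$ be maximal laminations converging in the Hausdorff topology, and let $\widetilde O$ be a neighborhood of $Y$ in $\T$. Then some neighborhood of $F_\mu(Y)$ is contained in $F_{\mu_k}(\widetilde O)$ for all large $k$.
\end{lemma}

\begin{proof}
The horocyclic foliation is jointly continuous in the metric and the maximal lamination. Much finer statements appear in \cite{CF24b}, so we only recall the reason. Let $Y_k\to Y'$, and represent these points by smoothly converging metrics. The complementary triangles of $\mu_k$ and their unfoliated central regions converge to those of $\mu$. Outside the central regions, the foliations are tangent to uniformly Lipschitz line fields, and their transverse measures are the unit conormals. These line fields converge on the dense complement of $\mu$, and so they converge uniformly. Cut $F_\mu(Y')$ into finitely many foliated rectangles along transverse arcs. The same arcs cut $F_{\mu_k}(Y_k)$ into nearby rectangles, together with boundedly many rectangles of bounded length whose measures tend to zero. Hence $F_{\mu_k}(Y_k)\to F_\mu(Y')$.

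It follows that $F_{\mu_k}\to F_\mu$ uniformly on a closed ball around $Y$. Since $F_\mu$ is an open embedding, the lemma follows from the homotopy invariance of degree.
\end{proof}

\subsection*{Shear-bend coordinates.}
Let $q_0=q(x_0,y_0)$ be generic and let $\mu:=\Im q_0$. The space of real transverse cocycles to $\mu$ is identified with $H$ by an isomorphism defined over $\mathbb Q$: the weights on a train track snugly carrying $\mu$ are the periods of the dual arcs between zeros. Under this isomorphism the shear cocycle of $Y$ is the real part of the period of the differential with foliations $F_\mu(Y)$ and $\mu$; see \cite{Mir08a} and \cite[\S\S10--13]{CF24a}. Shear cocycles thus identify $\MF(\mu)$ with an open cone $\mathcal C\subseteq H$, extending the chart $\RR_{>0}V$. Let $\Gamma\subseteq H$ be the lattice of cocycles with values in $2\pi\ZZ$. It is commensurable with $2\pi H_\ZZ$.

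\begin{theorem}[Bonahon \cite{Bon96}]\label{theo:bonahon}
There is a map $Z\mapsto\rho_Z$ from $\mathcal C+iH$ to $\mathcal X_g$ with the following properties.
\begin{enumerate}
\item It induces a biholomorphism from $\mathcal C+i(H/\Gamma)$ onto an open subset of $\mathcal X_g$.
\item If $\Re Z=F_\mu(Y)$, there is a $\rho_Z$-equivariant pleated map $\widetilde Y\to\HH^3$. It is $1$-Lipschitz and sends each leaf of $\mu$ isometrically to a geodesic.
\item The Fuchsian representation of $Y$ is $\rho_{F_\mu(Y)}$. For $t>0$, the holonomy of $\Gr_{t\mu}Y$ is $\rho_Z$ for some $Z$ with $\Re Z=F_\mu(Y)$.
\end{enumerate}
\end{theorem}

The last assertion holds because the holonomy of $\Gr_{t\mu}Y$ is obtained by bending $Y$ along $t\mu$ \cite{KT92}.

\subsection*{Teichm\"uller dynamics.}
Let $\cQ$ be the moduli space of unit area quadratic differentials with simple zeros, and let $\nu$ be its Masur--Veech probability measure. The geodesic and horocycle flows act on periods by
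\[
g_r(x,y)=(e^rx,e^{-r}y),\qquad u_s(x,y)=(x+sy,y).
\]
For generic $q\in\cQ$ put $\Hyp(q):=F_{\Im q}^{-1}(\Re q)\in\M$.

\begin{theorem}[{\cite{Mir08a}, \cite[Theorem B]{CF24b}}]\label{theo:CF}
If probability measures $\nu_k$ carried by generic differentials converge weak-$\star$ to $\nu$, then $\Hyp_*\nu_k$ converges weak-$\star$ to $\Hyp_*\nu=\bfm$.
\end{theorem}

Let $\ell_{\min}(q)$ be the length of the shortest saddle connection of $q$. The sets $\{\ell_{\min}\ge\eps\}$ are compact in $\cQ$. Let $\|\cdot\|_q$ be the Hodge norm on $H$, normalized so that $\|x\|_q=\|y\|_q=1$ when $q=q(x,y)$ has unit area.

\begin{theorem}\label{theo:dyn}
There are $\eps_0,\delta_0>0$, depending only on $g$, such that the following hold.
\begin{enumerate}
\item For $0\ne v\in H$ we have $|\frac{d}{dr}\log\|v\|_{g_rq}|\le1$. If $v$ is symplectically orthogonal to the real and imaginary parts of $\Per(q)$, the bound $1$ can be replaced by a smaller constant while $g_rq$ lies in a given compact subset of $\cQ$.
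\item Given a compact set $K\subseteq\cQ$, the set of $q\in K$ such that $\ell_{\min}(g_rq)<\eps_0$ for more than half of the times $r\in[0,R]$ has $\nu$-measure $O_K(e^{-\delta_0R})$.
\item For $f\in C_c^\infty(\cQ)$ and $S\ge1$,
\[
\Big\|\frac1S\int_0^Sf\circ u_s\,ds-\nu(f)\Big\|_{L^2(\nu)}=O_f(S^{-\delta_0}).
\]
\end{enumerate}
\end{theorem}

Part (1) is due to Forni \cite{For02}; see also \cite[\S3]{ABEM12}. Part (2) is the large deviations theorem of Athreya \cite{Ath06}; see also \cite[\S7]{Ara23}. Part (3) follows from the spectral gap of the $\mathrm{SL}_2(\RR)$ action \cite{AR12,AG13} and the resulting polynomial decay of matrix coefficients \cite{Rat87}.

\section{Locating the Fuchsian centers}\label{sec:quant}

\subsection*{Outline of this section.}
We prove that the shear coordinates of the surfaces $Y(X,\alpha)$ are the values of a perturbed antipodal map on a lattice. We compute the lengths of finitely many curves in two ways, once from the differential equation and once from a pleated surface. Comparing the answers determines the shears of the holonomy, and holomorphy then determines the bending.

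\subsection*{The quantization rule.}
For the rest of this section fix a generic differential $q_0=q(x_0,y_0)\in Q(X_0)$ and put $\mu:=\Im q_0$. Implicit constants may depend on $q_0$.

\begin{theorem}\label{theo:quant}
There are a coordinate ball $B\subseteq\T$ centered at $X_0$, a ball $W$ centered at $y_0$, and, for all large $t$, smooth maps $\Sigma_t\colon B\times W\to H$ such that
\begin{equation}\label{eq:close}
\|\Sigma_t-\Sigma\|_{C^k(B\times W)}=O_k(1/t)\quad\text{for every }k\ge0
\end{equation}
and the following holds. Say that $\alpha\in\MF(\ZZ)$ and $a\in\Gamma\cap tW$ \emph{match} if
\[
F_\mu(Y(X,\alpha))=t\,\Sigma_t(X,a/t)\quad\text{for all }X\in B.
\]
\begin{enumerate}
\item Every $a\in\Gamma\cap tW$ matches some $\alpha$ with $\Ext_{X_0}(\alpha)=O(t^2)$.
\item If $W'$ is a compact subset of the interior of $W$ and $t$ is large, then every $\alpha$ with $2\pi\alpha\in tW'$ matches some $a=2\pi\alpha+O(1)$.
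\end{enumerate}
\end{theorem}

The conclusions persist if $B$ and $W$ are replaced by smaller balls.

\subsection*{Lengths of transverse curves.}
Call a smooth closed curve on $X_0$ \emph{transverse} if it avoids the zeros of $q_0$ and is transverse to the vertical foliation. Such a curve $\gamma$ has a closed lift $\widehat\gamma$ to $\widehat X_0$ along which $\Re\omega>0$.

\begin{lemma}\label{lem:span}
There are transverse curves $\gamma_1,\dots,\gamma_d$ such that the functionals $u\mapsto u(\widehat\gamma_j)$ form a basis of $H^*$.
\end{lemma}

\begin{proof}
For rational $y$ near $y_0$, the surface $q(x_0,y)$ is a union of horizontal cylinders, and $\langle\cdot,y\rangle$ is a linear combination of the lifts of their core curves. The piecewise affine map to $q_0$ preserves the horizontal coordinate. After smoothing, it therefore takes the core curves to transverse curves. So a class which vanishes on the lifts of all transverse curves is symplectically orthogonal to a spanning subset of $H$, and must be zero.
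\end{proof}

Write $\ell_\rho(\gamma)$ for the translation length of $\rho(\gamma)$ in $\HH^3$.

\begin{lemma}\label{lem:wkb}
Let $\gamma$ be transverse. Uniformly for $q=q(x,y)$ near $q_0$, as $t\to\infty$,
\[
\ell_{\hol(t^2q)}(\gamma)=t\,x(\widehat\gamma)+O(1/t).
\]
\end{lemma}

\begin{proof}
Identify the Riemann surfaces near $X_0$ by a smooth family of diffeomorphisms. Along the lift of $\gamma$ to the universal cover, use the coordinate $z$ with $dz=\sqrt q$. Then $\Re\dot z$ is bounded below along $\gamma$ by a positive constant, and the deck transformation is a translation in $z$. The developing map of $t^2q$ is a ratio of solutions of
\[
u''=(t^2/4-b)\,u,
\]
where $2b$ is the Schwarzian of the reference structure in the coordinate $z$. The function $b$ is periodic along $\gamma$ and is bounded uniformly in $q$. The functions $v_\pm:=u\pm2u'/t$ satisfy
\[
v_\pm'=\pm\tfrac t2v_\pm\mp\tfrac bt(v_++v_-),
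\]
and the monodromy of this system represents the holonomy of $\gamma$. The ratio $m:=v_-/v_+$ satisfies $m'=-tm+\frac bt(1+m)^2$. Hence, for large $t$, the cone $|v_-|\le|v_+|$ is preserved as one moves forward along $\gamma$. Inside this cone the derivative of $\log|v_+|$ along $\gamma$ is $\frac t2\Re\dot z+O(1/t)$. The cone contains a basis of $\CC^2$. Going around $\gamma$ many times, we see that the spectral radius of the monodromy has logarithm $\frac t2x(\widehat\gamma)+O(1/t)$.
\end{proof}

\begin{lemma}\label{lem:stairs}
Let $\gamma$ be transverse and let $V$ be small enough. Uniformly for $x\in V$ and all $Z$ with $\Re Z=tx$, as $t\to\infty$,
\[
\ell_{\rho_Z}(\gamma)=t\,x(\widehat\gamma)+o(1).
\]
\end{lemma}

\begin{proof}
On the surfaces $q(x,y_0)$ with $x\in V$, the curve $\gamma$ stays uniformly transverse to the vertical foliation. Choose $\eta>0$ so that, on all of them, essential loops are longer than $2\eta$ and $\gamma$ is at distance more than $5\eta$ from the zeros. Approximate $\gamma$ by a staircase with a fixed number $N$ of steps, at distance at least $3\eta$ from the zeros. We take the vertical sides shorter than $\eta$, and the horizontal sides on regular leaves and of length bounded below. The horizontal sides all point forward, so their total length is $x(\widehat\gamma)$.

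Let $Y:=F_\mu^{-1}(tx)$. Consider a vertical segment $I$ on $q(x,y_0)$ of length less than $\eta$, at distance at least $\eta$ from the zeros. A horizontal separatrix travels a distance at least $\eta$ before it first meets $I$. It also travels at least $\eta$ between two meetings, since such an arc closes up along $I$ to an essential loop. Stretch horizontally by $t$ and pull back by the collapsing map. Then $I$ becomes an arc of the horocyclic foliation of $Y$. It meets $\mu$ in a set of length zero \cite{BS85}, so its length is at most
\[
3(4g-4)\sum_{j\ge1}e^{-j\eta t}=O(e^{-\eta t}).
\]

The staircase thus becomes a loop on $Y$ made of $N$ segments of leaves of $\mu$, of lengths $L_j\to\infty$ with $\sum_jL_j=t\,x(\widehat\gamma)$, joined by arcs of length $o(1)$. Apply the same bound to the vertical sides after sliding them forward by $1/t$. This shows that consecutive leaves are still within $o(1)$ of each other one unit of length after each junction. By Theorem \ref{theo:bonahon}(2), the same is true of their images in $\HH^3$. So the unit tangent vectors of the image geodesics at each junction differ by $o(1)$.

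Consequently $\rho_Z(\gamma)$ is conjugate to $D_1E_1\cdots D_NE_N$, where $D_j$ is diagonal with entries of modulus $e^{L_j/2}$ and $e^{-L_j/2}$, in that order, and $E_j$ is within $o(1)$ of the identity. The trace of this product has modulus $(1+o(1))\exp(\sum_jL_j/2)$.
\end{proof}

\subsection*{Shear-bend coordinates of the holonomy.}
Fix $V$ so that Lemma \ref{lem:stairs} applies to $\gamma_1,\dots,\gamma_d$.

\begin{proposition}\label{prop:Z}
There are a neighborhood $U$ of $q_0$ and, for all large $t$, holomorphic maps $Z_t\colon U\to\mathcal C+iH$ such that
\[
\hol(t^2q)=\rho_{Z_t(q)}\quad\text{and}\quad Z_t(q)=t\Per(q)+O(1)\qquad\text{for all }q\in U.
\]
\end{proposition}

\begin{proof}
Let $U_1$ be an open ball around $q_0$ in period coordinates on which Lemma \ref{lem:wkb} applies to all the $\gamma_j$, and such that $\Re\Per(\overline{U_1})$ lies in the interior of $V$. The set $K_t:=\{\rho_Z\mid\Re Z\in tV\}$ is compact, so
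\[
\Omega_t:=\{q\in U_1\mid\hol(t^2q)\in K_t\}
\]
is closed in $U_1$. If $q\in\Omega_t$ and $\hol(t^2q)=\rho_Z$, then Lemmas \ref{lem:span}, \ref{lem:wkb}, and \ref{lem:stairs} give
\begin{equation}\label{eq:real}
|\Re Z-t\,\Re\Per(q)|\le1
\end{equation}
for large $t$. In particular $\Re Z$ lies in the interior of $tV$. By Theorem \ref{theo:bonahon}(1), $\Omega_t$ is also open.

To see that $\Omega_t$ is non-empty, consider $Y_t:=\pr_{t\mu}X_0$. By Theorem \ref{theo:dumas}(1), $\Sch(X_0,t\mu)=t^2q_t$ with $q_t\to q_0$. By Theorems \ref{theo:dumas}(2) and \ref{theo:horo}, $F_\mu(Y_t)=s_tx_t$ with $x_t\to x_0$ and $s_t\to\infty$. By Theorem \ref{theo:bonahon}(3), $\hol(t^2q_t)=\rho_Z$ with $\Re Z=s_tx_t$. Computing the length of $\gamma_1$ by both lemmas shows that $s_t/t\to1$. Hence $q_t\in\Omega_t$ for large $t$.

Therefore $\Omega_t=U_1$. Since $U_1$ is simply connected, $q\mapsto\hol(t^2q)$ lifts to a holomorphic map $Z_t\colon U_1\to\mathcal C+iH$. The lift may be changed by an element of $i\Gamma$, so we can assume that $Z_t(q_0)-t\Per(q_0)$ is bounded. The holomorphic function $Z_t-t\Per$ has bounded real part by \eqref{eq:real}. By the Borel--Carath\'eodory inequality it is bounded on a smaller ball $U$.
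\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:quant}]
By Cauchy's estimates, $Z_t/t=\Per+O(1/t)$ in every $C^k$ norm near $q_0$. The map $(X,q)\mapsto(X,\Im\Per(q))$ is a local diffeomorphism. So, for large $t$, the map $(X,q)\mapsto(X,\Im Z_t(q)/t)$ is a diffeomorphism from a fixed neighborhood $U'$ of $q_0$ onto a set containing a fixed product $B\times W$. We may assume that $\JS(B\times W)$ is relatively compact in $U'$. The inverse map $(X,y)\mapsto J_t(X,y)\in Q(X)$ is within $O(1/t)$ of $\JS$ in every $C^k$ norm. Put
\[
\Sigma_t(X,y):=\Re Z_t(J_t(X,y))/t.
\]
Then \eqref{eq:close} holds.

Let $a\in\Gamma\cap tW$. By Theorem \ref{theo:bonahon}, the holonomy of $t^2J_t(X,a/t)$ is the Fuchsian representation of $F_\mu^{-1}(t\Sigma_t(X,a/t))$. By Goldman's theorem this structure is $\Sch(X,2\pi\alpha)$ for some $\alpha\in\MF(\ZZ)$. The grafting lamination depends continuously on the projective structure and $\MF(\ZZ)$ is discrete, so $\alpha$ does not depend on $X\in B$. Theorem \ref{theo:dumas}(1) gives $\Ext_{X_0}(\alpha)=O(t^2)$. This proves (1).

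Now let $2\pi\alpha\in tW'$. By Theorem \ref{theo:dumas}(1), $\Sch(X_0,2\pi\alpha)=t^2q$ with $q=\JS(X_0,2\pi\alpha/t)+O(1/t)$, and so $q\in U'$. The holonomy is Fuchsian, so $a:=\Im Z_t(q)$ belongs to $\Gamma$ by Theorem \ref{theo:bonahon}. By Proposition \ref{prop:Z}, $a=2\pi\alpha+O(1)$. Thus $a\in tW$ and $q=J_t(X_0,a/t)$. The multi-curve attached to $a$ in the previous paragraph is therefore $\alpha$. This proves (2).
\end{proof}

\section{The geometry of the antipodal map}\label{sec:antipodal}

\subsection*{Outline of this section.}
We establish two non-degeneracy properties of the antipodal map. Lemma \ref{lem:codirection} concerns its dependence on $X$ and is used to prove equidistribution. Proposition \ref{prop:dioph} concerns its curvature for fixed $X$ and is used to prove density.

\subsection*{Varying the Riemann surface.}
Consider the real cotangent vector
\[
\vartheta_{X,y}:=\langle\Sigma(X,y),d_X\Sigma(X,y)\rangle\in T_X^*\T.
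\]

\begin{lemma}\label{lem:codirection}
For every Beltrami differential $\beta$ on $X$,
\[
\vartheta_{X,y}(\beta)=2\,\Im\int_X\beta\cdot\JS(X,y).
\]
Consequently, if $B$ and $W$ are small, there is $c>0$ such that
\begin{equation}\label{eq:transverse}
|\vartheta_{X,y}\wedge\vartheta_{X,y'}|\ge c\,|y\wedge y'|\quad\text{for all }X\in B\text{ and }y,y'\in W.
\end{equation}
\end{lemma}

\begin{proof}
Move $X$ in the direction $\beta$, keeping $y$ fixed, and trivialize the family so that the zeros of $q=\JS(X,y)$ do not move. The $(0,1)$-part of $\dot\omega$ is $\beta\omega$. Since $dz\wedge d\bar z$ is $-2i$ times the area element,
\[
\langle[\omega],[\dot\omega]\rangle=\frac12\int_{\widehat X}\omega\wedge\beta\omega=-2i\int_X\beta q.
\]
Here $[\omega]=\Sigma+iy$ and $[\dot\omega]=\dot\Sigma$ is real. Taking real parts gives the formula. It shows that $y\mapsto\vartheta_{X,y}$ is a homogeneous local diffeomorphism. It therefore induces a local diffeomorphism of projective spaces, which gives \eqref{eq:transverse}.
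\end{proof}

\subsection*{The cubic form.}
For the rest of this section fix an arbitrary $X\in\T$. We work near a differential $q\in Q(X)$ with simple zeros, where we use $x=\Re\Per$ as a coordinate on $Q(X)$. Write $\Per=x+iG(x)$, so that $G$ is the inverse of $\Sigma(X,\cdot)$. The derivative $DG_x$ is the Hodge star operator of $\widehat X$, and so it is symplectic. For $u\in H$ put $\widetilde u:=u+iDG_x(u)\in H^{1,0}\cong Q(X)$. The vector $\widetilde x$ corresponds to $2q$.

Define a complex trilinear form on $Q(X)$ by
\[
C(\phi,\psi,\chi):=\langle\partial_\phi\Per,\partial_\psi\partial_\chi\Per\rangle.
\]
As $H^{1,0}$ is isotropic, the second derivative may be computed in any coordinates on $Q(X)$. Using the coordinate $x$, we find
\begin{equation}\label{eq:ReC}
\Re C(\widetilde u,\widetilde v,\widetilde w)=-\langle DG_x(u),D^2G_x(v,w)\rangle.
\end{equation}

\begin{lemma}\label{lem:cubic}
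The form $C$ is symmetric, and $C(\phi,\cdot,\cdot)=0$ if and only if $\phi\in\CC q$.
\end{lemma}

\begin{proof}
In linear coordinates, $\partial_\phi\Per=[\phi/2\omega]$ and $\partial_\psi\partial_\chi\Per=[-\psi\chi/4\omega^3]$. Near a zero $p$ of $q$ choose a coordinate $z$ with $q=z\,dz^2$, and let $\phi(p)$ be the value of $\phi/dz^2$ at $p$. In the coordinate $\zeta=\sqrt z$ on $\widehat X$,
\[
\phi/\omega=(2\phi(p)+O(\zeta^2))\,d\zeta,\qquad \psi\chi/\omega^3=(2\psi(p)\chi(p)\zeta^{-2}+O(1))\,d\zeta.
\]
The reciprocity law for differentials of the first and second kinds gives
\[
C(\phi,\psi,\chi)=c\sum_{q(p)=0}\phi(p)\psi(p)\chi(p)
\]
for a constant $c\ne0$. So $C$ is symmetric and $q$ is in its kernel. A differential vanishing at all the zeros of $q$ is a multiple of $q$. It remains to show that an element of the kernel vanishes at these zeros.

Let $K$ be the canonical bundle, and suppose first that $g\ge3$. Then $\deg K^2\ge2g+1$, so the products $\psi\chi$ span $H^0(X,K^4)$ \cite{Mum70}. Since $H^1(X,K^2)=0$, sections of $K^4$ take arbitrary values at the zeros of $q$. The claim follows.

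If $g=2$, the hyperelliptic involution fixes every quadratic differential and permutes the four zeros of $q$ in two pairs. Evaluation at one point of each pair identifies $Q(X)/\CC q$ with $\CC^2$. In these coordinates $C$ is a non-zero multiple of $\phi_1\psi_1\chi_1+\phi_2\psi_2\chi_2$, which has trivial kernel.
\end{proof}

Consider pairs $(x,\Lambda)$, where $x$ is in the domain of $G$ and $\Lambda\subseteq H$ is a Lagrangian subspace containing $x$. Call such a pair \emph{curved} if the kernel of the trilinear form \eqref{eq:ReC}, restricted to $\Lambda$, is exactly $\RR x$. The kernel always contains $x$, so this is an open condition.

\begin{lemma}\label{lem:curved}
Curved pairs exist. If $(x,\Lambda)$ is curved, then $G$ does not map any neighborhood of $x$ in $\Lambda$ into a linear hyperplane.
\end{lemma}

\begin{proof}
Let $E\subseteq H^{1,0}$ be the Hermitian orthogonal complement of $\widetilde x$, with orthonormal basis $e_1,\dots,e_{n-1}$. For every real $s$, the real span of $\widetilde x,e^{is}e_1,\dots,e^{is}e_{n-1}$ corresponds to a Lagrangian $\Lambda_s\ni x$. By Lemma \ref{lem:cubic}, the $(n-1)\times(n-1)^2$ matrix $M$ with entries $C(e_j,e_k,e_l)$ has rank $n-1$. The pair $(x,\Lambda_s)$ is curved if $e^{3is}M+e^{-3is}\overline M$ also has rank $n-1$. Some maximal minor of $zM+\overline M$ is a non-zero polynomial in $z$. So this holds for all but finitely many values of $e^{6is}$.

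Now let $(x,\Lambda)$ be curved, and suppose that $\langle b,G(\cdot)\rangle$ vanishes near $x$ in $\Lambda$, with $b\ne0$. Differentiating once shows that $b$ is symplectically orthogonal to the Lagrangian $DG_x(\Lambda)$. So $b=DG_x(u)$ for some $u\in\Lambda$. Differentiating twice and using \eqref{eq:ReC} shows that $u\in\RR x$. By homogeneity, $G(x)=DG_x(x)\in\RR b$. The same argument applies at all nearby points of $\Lambda$. Thus the local diffeomorphism $G$ maps an open subset of $\Lambda$ into a line, which is impossible because $n\ge3$.
\end{proof}

\subsection*{Curved pants decompositions.}
If the vertical foliation $x$ is a weighted multi-curve $\sum_iw_iP_i$, then $x=\sum_iw_ip_i$ in $H$. Here $p_i\in H$ counts signed crossings of the lifts of the cylinder with core curve $P_i$. For every $v\in H$, the number $\langle v,p_i\rangle$ is, up to sign, the period of $v$ on a lift of $P_i$. The cylinders persist under small deformations, and their classes $p_i$ span an isotropic subspace.

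\begin{lemma}\label{lem:pants}
There is a curved pair $(x,\Lambda)$ such that $x=\sum_{i=1}^nw_iP_i$ is a pants decomposition with positive weights and $p_1,\dots,p_n$ is a basis of $\Lambda$.
\end{lemma}

\begin{proof}
For $k=1,\dots,n$ we construct a curved pair $(x,\Lambda)$ such that $x=\sum_{i\le k}w_iP_i$ with all $w_i>0$, the classes $p_1,\dots,p_k$ are linearly independent and lie in $\Lambda$, and at most one component of $S_g\setminus\bigcup_iP_i$ is not a pair of pants. For $k=1$ this is possible because curved pairs form a non-empty open set and weighted non-separating curves are dense in $\MF$.

Suppose that $k<n$, and let $R$ be the component which is not a pair of pants. Choose a small $v\in\Lambda$ outside the span of the $p_i$, so that $(x',\Lambda)$ is still curved for $x':=x+v$. Since $\langle v,p_i\rangle=0$, the $k$ cylinders remain vertical. Hence $x'=\sum_iw_i'P_i+\xi$, where $w_i'>0$ and $\xi$ is a measured lamination in the interior of $R$. We have $\xi\ne0$ because $x'$ is not in the span of the $p_i$.

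Weighted curves of any one topological type are dense among the measured laminations of $R$. Approximate $\xi$ by a weighted curve $w_{k+1}'P_{k+1}$ which is non-separating in $R$ if $R$ has positive genus, and which cuts off a pair of pants otherwise. Then $x'':=\sum_{i\le k+1}w_i'P_i$ is as close to $x'$ as we like. The span of $p_1,\dots,p_{k+1}$ is the span of $p_1,\dots,p_k,x''$. It is therefore an isotropic subspace of dimension $k+1$ close to a subspace of $\Lambda$. So it lies in a Lagrangian $\Lambda''$ close to $\Lambda$, and $(x'',\Lambda'')$ is curved.
\end{proof}

For $c>0$, call $y\in H$ \emph{$c$-Diophantine} if $|\langle b,y\rangle|\ge c|b|^{-d}$ for all non-zero $b\in H_\ZZ$. Call it \emph{Diophantine} if this holds for some $c>0$.

\begin{proposition}\label{prop:dioph}
Let $(x,\Lambda)$ be as in Lemma \ref{lem:pants}. For almost every $x'\in\Lambda$ near $x$, the vector $G(x')$ is Diophantine and $q(x',G(x'))\in Q(X)$ is generic.
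\end{proposition}

\begin{proof}
Kleinbock and Margulis \cite{KM98} proved the following. If $1,f_1,\dots,f_{d-1}$ are linearly independent real analytic functions on a ball, then at almost every point there is $c>0$ with $|b_0+\sum_jb_jf_j|\ge c|b|^{-d}$ for all non-zero $b\in\ZZ^d$. By Lemma \ref{lem:curved}, this applies to the ratios of the coordinates of $G|_\Lambda$, and it gives the first claim. A horizontal saddle connection would lift to an anti-invariant integral cycle with non-zero real period and zero imaginary period. This is impossible when $G(x')$ is Diophantine.
\end{proof}

\section{Density of Fuchsian holonomies}\label{sec:dense}

\subsection*{Outline of this section.}
We prove Theorem \ref{theo:dense}. We first express the condition $Y\in O$ in terms of lengths and twists along the pants decomposition of \S\ref{sec:antipodal}. We then find lattice points satisfying this condition on suitable arithmetic progressions.

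\subsection*{Lengths and twists.}
Fix $X\in\T$ and a non-empty open set $O\subseteq\M$. Let $P_i$, $p_i$, and $\Lambda$ be as in Lemma \ref{lem:pants}. By Proposition \ref{prop:dioph} we can choose positive weights so that $x_0:=\sum_iw_ip_i$ and $y_0:=G(x_0)$ define a generic differential $q_0\in Q(X)$. Apply Theorem \ref{theo:quant} to $q_0$. From now on in this section we omit $X$ from the notation $\Sigma$ and $\Sigma_t$.

Let $\ell_i\colon H\to\RR$ be evaluation on a lift of the core of the $i$-th vertical cylinder. The map $\ell:=(\ell_1,\dots,\ell_n)$ has kernel $\Lambda$, so it is onto $\RR^n$. Choose linear functionals $\tau_i$ with $\tau_i(p_j)=\delta_{ij}$. On the set $H^+$ where all the $\ell_i$ are positive, put
\[
\theta:=(\tau_1/\ell_1,\dots,\tau_n/\ell_n).
\]
Take $V$ so small that the $n$ cylinders persist on $q(x,y_0)$ for $x\in V$ and that all the $\tau_i$ are positive on $V$. By Proposition \ref{prop:dioph} there are $c>0$ and a compact set $\mathcal D\subseteq\Lambda\cap\operatorname{int}V$, of positive measure in $\Lambda$, such that $G(\mathcal D)$ lies in the interior of $W$ and consists of $c$-Diophantine vectors.

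\begin{lemma}\label{lem:target}
There are $\ell^*\in\RR_{>0}^n$ with distinct coordinates, a neighborhood $I$ of $\ell^*$, a non-empty open set $J\subseteq\RR^n/\ZZ^n$, and $R>0$ with the following property. If $\sigma\in\RR_{>0}V$ satisfies $\ell(\sigma)\in I$, $\theta(\sigma)\bmod\ZZ^n\in J$, and $\min_i\theta_i(\sigma)\ge R$, then $F_\mu^{-1}(\sigma)$ projects to $O$.
\end{lemma}

\begin{proof}
Let $\sigma\in H^+\cap\RR_{>0}V$. The core of the $i$-th cylinder of $q(\sigma,y_0)$ is a closed geodesic, so $i(\sigma,P_i)=\ell_i(\sigma)$. Adding $sp_i$ to $\sigma$ changes only this cylinder, by sliding one of its boundary components horizontally through $s$. This twists the vertical foliation along $P_i$ by transverse measure $s$. Let $T_i$ be the Dehn twist in the same direction, and write $T^m:=T_1^{m_1}\cdots T_n^{m_n}$ for $m\in\ZZ^n$.

By Dehn--Thurston coordinates \cite{PH92}, the foliations crossing every $P_i$ form a principal $\RR^n$-bundle over $\RR_{>0}^n$, with $\RR^n$ acting by twisting. The convex cone $\RR_{>0}V$ meets every fiber of $\ell$. So our chart extends equivariantly to an identification of $H^+$ with this bundle. In it, $T^m$ preserves $\ell$ and adds $m$ to $\theta$.

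The lamination $\mu$ crosses every $P_i$. Since its complementary regions are triangles, it meets each pair of pants in arcs of three isotopy classes. As $\min_im_i\to\infty$, the laminations $T^{-m}\mu$ converge in the Hausdorff topology to the maximal lamination $\mu_\infty$ formed by the $P_i$ and by these arcs spun around the $P_i$.

Let $\widetilde O\subseteq\T$ be the preimage of $O$. Choose $Y^*\in\widetilde O$ on which the lengths $\ell_i^*$ of the $P_i$ are distinct. The $P_i$ are leaves of $\mu_\infty$, so $\sigma^*:=F_{\mu_\infty}(Y^*)$ is a point of $H^+$ with $\ell(\sigma^*)=\ell^*$. By Lemma \ref{lem:cont}, a neighborhood $\mathcal N$ of $\sigma^*$ lies in $F_{T^{-m}\mu}(\widetilde O)$ whenever $\min_im_i$ is large. For suitable $I$, $J$, and $R$, the hypotheses on $\sigma$ give $T^{-m}\sigma\in\mathcal N$ for such an $m$. Then
\[
T^{-m}F_\mu^{-1}(\sigma)=F_{T^{-m}\mu}^{-1}(T^{-m}\sigma)\in\widetilde O.\qedhere
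\]
\end{proof}

\subsection*{Progressions of Fuchsian centers.}
We use two facts from the theory of uniform distribution. The first is van der Corput's estimate \cite[Theorem 5.13]{Tit86}. It implies that, if $k\ge2$ is fixed and a real function $\psi$ satisfies $|\psi^{(k)}|\asymp1/N$ on an interval of length at most $N$, then the sum of $e^{2\pi i\psi(j)}$ over the integers in that interval is $o(N)$. The second is the following.

\begin{lemma}\label{lem:line}
Let $y$ be $c$-Diophantine and let $\eta>0$ be small in terms of $c$ and $\Gamma$. For every $z\in H$ there are $a\in\Gamma$ and $0\le r\le\eta^{-3d}$ with $|a-z-ry|\le\eta$.
\end{lemma}

\begin{proof}
Rescale a smooth bump function to get a function $\varphi$ on $H/\Gamma$ of mean one, supported in the $\eta$-ball around $0$. Its Fourier coefficients satisfy $\sum_b|\widehat\varphi(b)|\,|b|^d=O(\eta^{-2d})$. As $\Gamma$ is commensurable with $2\pi H_\ZZ$, integrating the Fourier series term by term gives
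\[
\frac1R\int_0^R\varphi(z+ry)\,dr=1+O\big(\eta^{-2d}/cR\big).
\]
This is positive for $R=\eta^{-3d}$.
\end{proof}

\begin{proposition}\label{prop:hit}
Let $0<\eps<1/3$. For all large $t$ and every $x\in\mathcal D$, there is $a\in\Gamma$ with $|a-tG(x)|\le t^\eps$ such that $F_\mu^{-1}(t\Sigma_t(a/t))$ projects to $O$.
\end{proposition}

\begin{proof}
By compactness it is enough to argue along a sequence $t\to\infty$, with points $x=x_t\in\mathcal D$ converging to some $x_\infty$. Put $y:=G(x)$ and $M:=D\Sigma_y$. By homogeneity $My=x$. By \eqref{eq:close} and Taylor's formula, for $|z|\le t^\eps$,
\begin{equation}\label{eq:taylor}
t\,\Sigma_t(y+z/t)=tx+b+Mz+e(z),
\end{equation}
where $b:=t(\Sigma_t-\Sigma)(y)$ is bounded and
\begin{equation}\label{eq:error}
e=O(t^{2\eps-1}),\qquad De=O(t^{\eps-1}),\qquad D^je=O_j(t^{1-j})\quad(j\ge2).
\end{equation}

Let $\ell^*$, $I$, and $J$ be as in Lemma \ref{lem:target}. Write $\mathbf 1:=(1,\dots,1)$, and fix $\zeta>0$ so that $\ell^*+s\zeta\mathbf1$ is in the interior of $I$ for $0\le s\le1$. Since $\ell\circ M$ is onto, there are bounded $z_0,z_1\in H$ with
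\[
\ell(b+Mz_0)=\ell^*,\qquad\ell(Mz_1)=\zeta\mathbf1.
\]
Fix an integer $k$ with $(k-1)\eps\ge6d+2$, and put $N:=\lfloor t^{1/(k-1)}\rfloor$. Lemma \ref{lem:line}, with $\eta=N^{-2}$, provides $a_0,h\in\Gamma$ and $0\le r_0,r_1\le N^{6d}$ such that
\[
a_0=ty+z_0+r_0y+O(N^{-2}),\qquad h=z_1/N+r_1y+O(N^{-2}).
\]
For $0\le s\le1$ put $a(s):=a_0+sNh$ and $\sigma(s):=t\Sigma_t(a(s)/t)$. Then $a(j/N)\in\Gamma$ for every integer $j$. Both $|a(s)-ty|$ and $|Nh|$ are $O(N^{6d+1})$, so they are at most $t^\eps$ for large $t$. We have $\ell(x)=\ell(My)=0$. Thus \eqref{eq:taylor} and \eqref{eq:error} give
\[
\ell(\sigma(s))=\ell^*+s\zeta\mathbf1+o(1),\qquad\sigma(s)/t=x_\infty+o(1),
\]
where both errors tend to zero in $C^k([0,1])$. In particular $\sigma(s)\in\RR_{>0}V$ and $\ell(\sigma(s))\in I$. Moreover,
\[
\frac{\theta_i(\sigma(s))}t\longrightarrow\frac{\tau_i(x_\infty)}{\ell_i^*+\zeta s}\quad\text{in }C^k([0,1]),
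\]
and so all the $\theta_i(\sigma(s))$ tend to $+\infty$.

We claim that the points $\theta(\sigma(j/N))$, for $1\le j\le N$, equidistribute in $\RR^n/\ZZ^n$. Fix a non-zero $m\in\ZZ^n$. The numbers $\ell_i^*$ are distinct and the numbers $\tau_i(x_\infty)$ are positive, so the rational function
\[
R_m(s):=\sum_i\frac{m_i\tau_i(x_\infty)}{\ell_i^*+\zeta s}
\]
has a pole. Hence $R_m^{(k)}$ has finitely many zeros. The phase $\psi(j):=m\cdot\theta(\sigma(j/N))$ satisfies
\[
\psi^{(k)}(j)=tN^{-k}\big(R_m^{(k)}(j/N)+o(1)\big),\qquad tN^{-k}\asymp1/N.
\]
Remove from $[0,1]$ an arbitrarily small neighborhood of the zeros of $R_m^{(k)}$, and apply van der Corput's estimate on the remaining intervals. This gives $\sum_{j\le N}e^{2\pi i\psi(j)}=o(N)$, and the claim follows from Weyl's criterion.

So for large $t$ there is a $j$ with $\theta(\sigma(j/N))\bmod\ZZ^n\in J$. By Lemma \ref{lem:target}, the point $a:=a(j/N)$ has the required property.
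\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:dense}]
The set $\mathcal D$ has positive $n$-dimensional measure and $G$ is bi-Lipschitz on it. So $tG(\mathcal D)$ contains at least $c't^{n(1-\eps)}$ points at mutual distance more than $2t^\eps$, for some $c'>0$. Proposition \ref{prop:hit} turns them into as many distinct points $a\in\Gamma\cap tW$. By Theorem \ref{theo:quant}(1), each of them matches a multi-curve $\alpha$ with $\Ext_X(\alpha)=O(t^2)$, and $Y(X,\alpha)$ projects to $O$. These multi-curves are distinct because $\Sigma_t$ is injective on the small ball $W$. Take $t$ to be a small constant multiple of $L$. Since $\eps$ is arbitrary, the theorem follows.
\end{proof}

\section{The variance estimate}\label{sec:variance}

\subsection*{Outline of this section.}
We show that a test function evaluated on $Y(X,\alpha)$ averages out in one direction and is nearly constant along a complementary hyperplane; see Lemma \ref{lem:osc}. By Lemma \ref{lem:codirection} this hyperplane moves with $\alpha$, and so different multi-curves decorrelate. The outcome is Proposition \ref{prop:variance}.

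\subsection*{Expanding the chart.}
Fix a generic $q_0=q(x_0,y_0)\in Q(X_0)$ and the objects of Theorem \ref{theo:quant}. For $x\in V$, $y\in W$, and $t\ge1$, consider the unit area differential
\[
\Psi_t(x,y):=q\Big(tx,\frac{y}{t\langle x,y\rangle}\Big)=g_{\log t}\Psi_1(x,y).
\]
The map $\Psi_1\colon V\times W\to\cQ$ is a submersion, and it pushes Lebesgue measure to a measure bounded by a multiple of $\nu$. As $\nu$ is invariant under the geodesic flow, $\Psi_t$ has the same property with the same constant.

If $\alpha$ and $a$ match, put
\begin{equation}\label{eq:qalpha}
q_\alpha(X):=\Psi_t(\Sigma_t(X,a/t),y_0)\in\cQ.
\end{equation}
This is the unit area differential with vertical foliation $F_\mu(Y(X,\alpha))$ and horizontal foliation proportional to $\mu$. So it is generic, it does not depend on $t$, and
\begin{equation}\label{eq:hyp}
\Hyp(q_\alpha(X))=Y(X,\alpha).
\end{equation}

\begin{lemma}\label{lem:hodge}
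There is $0<\delta\le\min\{\delta_0,1\}$, depending only on $g$, with the following property. If $V$ and $W$ are small, there are sets $E_t\subseteq V$ of measure $O(t^{-\delta})$ such that, for all $x\in V\setminus E_t$, $y\in W$, and $v\in H$,
\[
\|v\|_{\Psi_t(x,y)}=O\big(t\,|\langle x,v\rangle|+t^{1-\delta}|v|\big).
\]
\end{lemma}

\begin{proof}
Let $E_t$ be the set of $x$ such that, for some $y\in W$, we have $\ell_{\min}(g_r\Psi_1(x,y))<\eps_0/2$ for more than half of the times $r\in[0,\log t]$. For $y,y'\in W$, the piecewise affine map from $\Psi_1(x,y)$ to $\Psi_1(x,y')$ has lower triangular derivative close to the identity. Its conjugates by $g_r$, for $r\ge0$, are therefore $2$-bi-Lipschitz. So if $x\in E_t$, then for every $y'\in W$ the differential $\Psi_1(x,y')$ lies in the exceptional set of Theorem \ref{theo:dyn}(2). Hence $E_t$ has measure $O(t^{-\delta_0})$.

Let $x\notin E_t$. Write $v=c_1x+c_2y+v_0$, with $v_0$ symplectically orthogonal to $x$ and $y$. Then $c_2=\langle x,v\rangle/\langle x,y\rangle$, and $c_1$ and $v_0$ are $O(|v|)$. At $\Psi_t(x,y)$ the Hodge norms of $x$ and $y$ are $1/t$ and $t\langle x,y\rangle$. By Theorem \ref{theo:dyn}(1), applied to the compact set $\{\ell_{\min}\ge\eps_0/2\}$, the Hodge norm of $v_0$ is $O(t^{1-\delta}|v|)$ for some $\delta=\delta(g)>0$.
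\end{proof}

\subsection*{Directions of oscillation.}
Fix a real function $f\in C_c^\infty(\cQ)$, on which implicit constants may now depend. Put
\[
f_t(x):=f(\Psi_t(x,y_0))-\nu(f),\qquad h_s(x):=x+\frac{s\,y_0}{t^2\langle x,y_0\rangle}.
\]
The definitions give $\Psi_t(h_s(x),y_0)=u_s\Psi_t(x,y_0)$. Let $V'$ be the ball concentric with $V$ of half the radius.

\begin{lemma}\label{lem:osc}
The function $f_t$ is $O(t^2)$-Lipschitz on $V$. Moreover, the following hold for large $t$.
\begin{enumerate}
\item For $x,x'\in V\setminus E_t$,
\[
|f_t(x)-f_t(x')|=O\big(t^2|\langle x,x'\rangle|+t^{2-\delta}|x-x'|\big).
\]
\item For $1\le S\le t$,
\[
\int_{V'}\Big|\frac1S\int_0^Sf_t(h_s(x))\,ds\Big|\,dx=O(S^{-\delta}+S^2t^{-\delta}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that two unit area differentials $q$ and $q'$ are joined by a straight segment in period coordinates, with difference vector $\Delta\in H\otimes\CC$. Then
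\begin{equation}\label{eq:segment}
|f(q)-f(q')|=O\big(\max\{\|\Delta\|_q,\|\Delta\|_{q'}\}\big).
\end{equation}
Indeed, there is nothing to prove unless one endpoint is in the support of $f$ and the maximum is small. In that case the segment lies in one of finitely many period charts, on which $f$ is Lipschitz.

The periods of $\Psi_t(x',y_0)$ and $\Psi_t(x,y_0)$ differ by
\[
\Delta=t(x'-x)+i\,O(|x-x'|)\,y_0/t.
\]
At either endpoint the imaginary part has Hodge norm $O(|x-x'|)$. The real part has Hodge norm $O(t^2|x-x'|)$ by Theorem \ref{theo:dyn}(1), which gives the Lipschitz bound. If $x,x'\notin E_t$, we can use Lemma \ref{lem:hodge} at both endpoints instead. Since $\langle x,x'-x\rangle=\langle x',x'-x\rangle=\langle x,x'\rangle$, this gives (1).

For (2), let $x\notin E_t$, $y\in W$, and $0\le s\le S$. The periods of $u_s\Psi_t(x,y)$ and $u_s\Psi_t(x,y_0)$ differ by $(s+i)v/t$, where
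\[
v:=\frac y{\langle x,y\rangle}-\frac{y_0}{\langle x,y_0\rangle}\quad\text{satisfies}\quad\langle x,v\rangle=0.
\]
By Theorem \ref{theo:dyn}(1), applying $u_s$ changes Hodge norms by a factor $O(S)$. So Lemma \ref{lem:hodge} and \eqref{eq:segment} give
\[
f_t(h_s(x))=f(u_s\Psi_t(x,y))-\nu(f)+O(S^2t^{-\delta}).
\]
Average over $s$, take absolute values, and integrate over $x\in V'\setminus E_t$ and $y\in W$. As $\Psi_t$ pushes Lebesgue measure to a measure bounded by a fixed multiple of $\nu$, Theorem \ref{theo:dyn}(3) bounds the main term by $O(S^{-\delta})$. The set $E_t$ contributes $O(t^{-\delta})$.
\end{proof}

\subsection*{Decorrelation.}
Shrink $B$ and $W$ so that \eqref{eq:transverse} holds, and so that, for large $t$ and $y\in W$, the maps $\Sigma_t(\cdot,y)$ are uniformly bi-Lipschitz embeddings of a fixed neighborhood of $\overline B$ into $V'$. Let $dX$ be Lebesgue measure on the coordinate ball $B$. Put
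\[
\eps:=\delta/10,\qquad\kappa:=\eps\delta/2.
\]

\begin{proposition}\label{prop:decor}
If $y,y'\in W$ and $|y\wedge y'|\ge t^{-\eps}$, then
\[
\int_Bf_t(\Sigma_t(X,y))\,f_t(\Sigma_t(X,y'))\,dX=O(t^{-2\kappa}).
\]
\end{proposition}

\begin{proof}
Write $A:=\Sigma_t(\cdot,y)$ and $A':=\Sigma_t(\cdot,y')$, and denote the integral by $\mathcal I$. The one-forms $\vartheta:=\langle A,dA\rangle$ and $\vartheta':=\langle A',dA'\rangle$ are bounded in $C^1$. By \eqref{eq:close} and \eqref{eq:transverse}, $|\vartheta\wedge\vartheta'|$ is at least a constant times $t^{-\eps}$ on $B$. Let $v$ be the vector field of least pointwise norm such that
\[
\vartheta(v)=1,\qquad\vartheta'(v)=0.
\]
It is a polynomial in $\vartheta$ and $\vartheta'$ divided by $|\vartheta\wedge\vartheta'|^2$, so $\|v\|_{C^1}=O(t^{4\eps})$.

Let $0\le s\le S:=t^\eps$, and put $X_s:=X+st^{-2}v(X)$. The map $X\mapsto X_s$ is within $O(t^{5\eps-2})$ of the identity in $C^1$. Changing variables,
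\begin{equation}\label{eq:shift}
\mathcal I=\int_Bf_t(A(X_s))\,f_t(A'(X_s))\,dX+O(t^{-1}).
\end{equation}
The points $A(X_s)$ and $h_s(A(X))$ are at distance $O(t^{5\eps-2})$, and so are the points $A'(X)$ and $A'(X_s)$. By Taylor's formula and the choice of $v$,
\begin{align*}
\langle A(X_s),h_s(A(X))\rangle&=st^{-2}(1-\vartheta(v))+O(t^{10\eps-4})=O(t^{-3}),\\
\langle A'(X),A'(X_s)\rangle&=st^{-2}\vartheta'(v)+O(t^{10\eps-4})=O(t^{-3}).
\end{align*}
Each of these four points is a uniformly bi-Lipschitz function of $X$. So all four avoid $E_t$, except for $X$ in a set of measure $O(t^{-\delta})$. Lemma \ref{lem:osc}(1) now turns \eqref{eq:shift} into
\[
\mathcal I=\int_Bf_t(h_s(A(X)))\,f_t(A'(X))\,dX+O(t^{-\delta/2}).
\]
Average over $s\in[0,S]$. The second factor is bounded and does not depend on $s$. Substituting $x=A(X)$ and using Lemma \ref{lem:osc}(2), we get
\[
\mathcal I=O(S^{-\delta}+S^2t^{-\delta}+t^{-\delta/2})=O(t^{-\eps\delta}).\qedhere
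\]
\end{proof}

\begin{proposition}\label{prop:variance}
Let $W'$ be a compact subset of the interior of $W$. For large $t$ and any real coefficients with $|c_\alpha|\le1$, the function
\[
D_t(X):=t^{-d}\sum_{2\pi\alpha\in tW'}c_\alpha\big(f(q_\alpha(X))-\nu(f)\big)
\]
is $O(t^2)$-Lipschitz on $B$ and satisfies $\int_BD_t^2\,dX=O(t^{-2\kappa})$.
\end{proposition}

\begin{proof}
Integral multi-curves lie in a lattice in the chart, so the sum has $O(t^d)$ terms. By Theorem \ref{theo:quant}(2) and \eqref{eq:qalpha}, the term indexed by $\alpha$ is $c_\alpha f_t(\Sigma_t(X,y_\alpha))$, where $y_\alpha=2\pi\alpha/t+O(1/t)$ does not depend on $X$. The Lipschitz bound follows from Lemma \ref{lem:osc}. Now expand the square. There are $O(t^{2d-\eps})$ pairs $(\alpha,\beta)$ with $|y_\alpha\wedge y_\beta|<t^{-\eps}$, and we bound their contribution trivially. Proposition \ref{prop:decor} applies to all the other pairs.
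\end{proof}

\section{Equidistribution of Fuchsian holonomies}\label{sec:equi}

\subsection*{Outline of this section.}
We deduce a weighted form of Theorem \ref{theo:equi} from Proposition \ref{prop:variance}. We then choose the weights so as to obtain simultaneous equidistribution with critical graphs. The constant $\kappa=\kappa(g)>0$ is the one from \S\ref{sec:variance}.

\subsection*{From variance to equidistribution.}

\begin{theorem}\label{theo:weights}
For every bounded function $w\colon\MF(\ZZ)\to\RR$ there is a set $\mathcal E_w\subseteq\T$ of Hausdorff dimension at most $6g-6-\kappa$ with the following property. For every $X\notin\mathcal E_w$ and every bounded continuous $\varphi\colon\M\to\RR$,
\begin{equation}\label{eq:weights}
\lim_{L\to\infty}L^{-(6g-6)}\sum_{\alpha\in\mathcal S(X,L)}w(\alpha)\big(\varphi(Y(X,\alpha))-\bfm(\varphi)\big)=0.
\end{equation}
\end{theorem}

Theorem \ref{theo:equi} is the case $w\equiv1$.

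\begin{proof}
We may assume that $0\le w\le1$. Put $t_k:=e^{\sqrt k}$.

First fix $q_0$, $B$, and $W$ as in \S\ref{sec:variance}. Let $\chi$ be a continuous function with values in $[0,1]$ and compact support in the interior of $W$, and let $f\in C_c^\infty(\cQ)$. Define $D_t$ as in Proposition \ref{prop:variance}, with $c_\alpha:=w(\alpha)\chi(2\pi\alpha/t)$. Fix $\eta>0$. If $|D_t(X)|\ge\eta$, then $|D_t|\ge\eta/2$ at all points of $B$ within a constant times $t^{-2}$ of $X$. By the variance bound, the set $\{|D_t|\ge\eta\}$ can therefore be covered by $O_\eta(t^{2d-2\kappa})$ balls of radius $t^{-2}$. For $s>d-\kappa$ we have
\[
\sum_kt_k^{2d-2\kappa}\,t_k^{-2s}<\infty.
\]
So the set of $X$ with $|D_{t_k}(X)|\ge\eta$ for infinitely many $k$ has dimension at most $d-\kappa$.

Take the union of these sets over rational $\eta$ and over countable uniformly dense families of functions $\chi$ and $f$. Let $X\in B$ lie outside this union. For every $\chi$, the measures
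\[
\nu_k:=t_k^{-d}\sum_\alpha w(\alpha)\chi(2\pi\alpha/t_k)\,\delta_{q_\alpha(X)}
\]
have bounded masses $m_k$, and $\nu_k-m_k\nu\to0$ weak-$\star$. Along a subsequence on which $m_k$ has a positive limit, Theorem \ref{theo:CF} gives $\Hyp_*(\nu_k/m_k)\to\bfm$. The limit is a probability measure, so the convergence holds against all bounded continuous functions. Subsequences on which $m_k\to0$ need no argument. By \eqref{eq:hyp} we conclude that
\begin{equation}\label{eq:local}
t_k^{-d}\sum_\alpha w(\alpha)\chi(2\pi\alpha/t_k)\big(\varphi(Y(X,\alpha))-\bfm(\varphi)\big)\longrightarrow0.
\end{equation}

Now let $q_0$ vary. The interiors of countably many products $B_j\times W_j$ cover all pairs $(X,\lambda)$ with $\lambda$ maximal. Let $\mathcal E_w$ be the union of their exceptional sets, and fix $X\notin\mathcal E_w$. The interiors of those $W_j$ with $X\in B_j$ cover a subset of $\MF$ of full Thurston measure. By a partition of unity, the indicator function of $\{\Ext_X\le1\}$ can be approximated from below, in $L^1$ of the Thurston measure, by finite sums of functions $\chi$ for which \eqref{eq:local} holds. The rescaled counting measures on $\MF(\ZZ)$ converge to the Thurston measure, which vanishes on $\{\Ext_X=1\}$. So the error made in this approximation is arbitrarily small in the limit. This proves \eqref{eq:weights} along the sequence $L_k:=t_k/2\pi$.

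Finally, $L_{k+1}/L_k\to1$. Hence $\#\mathcal S(X,L_{k+1})-\#\mathcal S(X,L_k)=o(L_k^d)$, and \eqref{eq:weights} holds for all $L$.
\end{proof}

\subsection*{Simultaneous equidistribution.}
Let $\vec\gamma$ be an ordered, oriented simple closed multi-curve. For $\vec\alpha\in\Mod_g\cdot\vec\gamma$, let $\alpha\in\MF(\ZZ)$ be the underlying multi-curve, and let $s(X,\vec\gamma,L)$ be the number of such $\vec\alpha$ with $\Ext_X(\alpha)\le L^2$. As in \cite{AC23}, let $\Xi^1(X,\vec\alpha)$ be the critical graph of $\JS(X,\alpha)$ rescaled by $1/\Ext_X(\alpha)$. It is a point of the moduli space $\MRG$ of metric ribbon graph spines of $S_g\setminus\vec\gamma$ with matching boundary lengths and total boundary length two. Let $\eta_{\mathrm{Kon}}$ be the fibered Kontsevich measure on $\MRG$ defined in \cite[\S5]{AC23}, normalized to have mass one. Let $\mu^X_{\mathrm{Thu}}$ be the probability measure on $\PMF$ obtained by projecting the normalized Thurston measure of $\{\Ext_X\le1\}$.

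We use two results of Arana-Herrera and Calderon. By \cite[Theorem 6.12]{AC23}, for every $X$ the pairs $([\alpha],\Xi^1(X,\vec\alpha))$ equidistribute to $\mu^X_{\mathrm{Thu}}\otimes\eta_{\mathrm{Kon}}$. By \cite[Propositions 3.6 and 4.3]{AC23}, the rescaled critical graphs vary equicontinuously with $X$ once an arbitrarily small proportion of the multi-curves is discarded. In particular, for every $h\in C_c(\MRG)$,
\begin{equation}\label{eq:stable}
\lim_{X'\to X}\ \limsup_{L\to\infty}\ L^{-d}\sum_{\Ext_X(\alpha)\le L^2}\big|h(\Xi^1(X,\vec\alpha))-h(\Xi^1(X',\vec\alpha))\big|=0,
\end{equation}
where the sum is over $\vec\alpha\in\Mod_g\cdot\vec\gamma$.

\begin{theorem}\label{theo:joint}
There is a set $\mathcal E\subseteq\T$ of Hausdorff dimension at most $6g-6-\kappa$ such that, for every $X\notin\mathcal E$ and every ordered, oriented simple closed multi-curve $\vec\gamma$,
\[
\lim_{L\to\infty}\frac1{s(X,\vec\gamma,L)}\sum_{\substack{\vec\alpha\in\Mod_g\cdot\vec\gamma\\ \Ext_X(\alpha)\le L^2}}\delta_{[\alpha]}\otimes\delta_{\Xi^1(X,\vec\alpha)}\otimes\delta_{Y(X,\alpha)}=\mu^X_{\mathrm{Thu}}\otimes\eta_{\mathrm{Kon}}\otimes\bfm
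\]
in the weak-$\star$ topology for measures on $\PMF\times\MRG\times\M$.
\end{theorem}

\begin{proof}
Let $\chi$, $h$, and $X'$ range over countable dense subsets of $C(\PMF)$, $C_c(\MRG)$, and $\T$, respectively. Each choice of these and of $\vec\gamma$ defines a bounded weight
\[
w(\alpha):=\sum_{\vec\alpha}\chi([\alpha])\,h(\Xi^1(X',\vec\alpha)),
\]
where the sum is over the $\vec\alpha\in\Mod_g\cdot\vec\gamma$ with underlying multi-curve $\alpha$. Let $\mathcal E$ be the union of the countably many sets $\mathcal E_w$, and fix $X\notin\mathcal E$. Apply Theorem \ref{theo:weights}, and then let $X'\to X$ using \eqref{eq:stable}. For every $\varphi\in C_c(\M)$ this gives
\[
\sum_{\Ext_X(\alpha)\le L^2}\chi([\alpha])\,h(\Xi^1(X,\vec\alpha))\big(\varphi(Y(X,\alpha))-\bfm(\varphi)\big)=o(L^d).
\]
By \cite{Mir08b}, $s(X,\vec\gamma,L)$ is asymptotic to a positive multiple of $L^d$. So, by \cite[Theorem 6.12]{AC23}, the averages of $\chi\otimes h\otimes\varphi$ converge to $\mu^X_{\mathrm{Thu}}(\chi)\,\eta_{\mathrm{Kon}}(h)\,\bfm(\varphi)$. Such products span a uniformly dense subspace of the compactly supported continuous functions, and the theorem follows.
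\end{proof}

\end{document}
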